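\documentclass[12pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\tr}{tr}

\title{An Exact Transference Principle\\ for Strong Gaussian Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Strong approximation places an empirical process and its Gaussian limit on one probability space so that their paths are uniformly close. For multivariate index classes such as half-spaces, the classical constructions need a regular density and lose logarithmic factors, while those valid for every distribution lose powers of the sample size. We show that the optimal distribution-free error has the same order as the combinatorial discrepancy of the class. Let $h$ grow regularly with exponent strictly between $1/5$ and $1/2$. Then a uniformly bounded class has discrepancy $O(h(n))$ if and only if its empirical sums can be coupled with Gaussian sums with mean error $O(h(n))$, uniformly over all distributions. No entropy or smoothness condition is imposed, no logarithm is lost, and one coupling serves all sample sizes. The proof combines second-order optimality in a transport problem with a cost function built from Gaussian denoising. For half-spaces in $\R^d$, $d\ge2$, it gives the optimal normalised rate $n^{-1/(2d)}$ under every distribution.
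\end{abstract}

\section{Introduction}\label{sec:intro}

Many statistical procedures depend on the data through an empirical process. A central limit theorem identifies the Gaussian limit of that process. A strong approximation goes further: it constructs the two processes jointly and bounds the largest difference between them, so that one error bound applies to all Lipschitz functionals at once.

Koml\'os, Major and Tusn\'ady \cite{KMT} found the optimal error for the distribution function on the line. Extending their theorem to other index classes has been a long-standing problem \cite{DP,Beck,Massart,Kolt,Rio,BM,CY}. The available constructions, described in Section~\ref{sec:review}, are of two kinds. Dyadic constructions give good exponents, but need the class to be compatible with a partition of the sample space. Finite-dimensional constructions apply to every distribution, but give much smaller exponents.

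The known obstruction comes from another subject. Beck \cite{Beck} used irregularities of distribution to show that a sample, being discrete, cannot follow a Gaussian process too closely. This suggests a question.
\begin{center}
\emph{Is discrepancy the only obstruction? That is, is there a coupling that\\
(a) has error of the order of the discrepancy, with no logarithmic loss;\\
(b) requires nothing else of the index class;\\
(c) exists for every distribution; and\\
(d) works for all sample sizes simultaneously?}
\end{center}
We answer yes whenever the discrepancy bound grows regularly with exponent in $(1/5,1/2)$. The paper makes three contributions.
\begin{itemize}
\item[(a)] \emph{Methodology}. We bound the transport distance to a Gaussian law, in an arbitrary norm, through the Hessian of a smoothed version of the norm. We then construct a smoothing for which this bound has the right order.
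\item[(b)] \emph{Theory}. Theorem~\ref{thm:main} converts discrepancy bounds into coupling bounds and coupling bounds into discrepancy bounds. Only constant factors are lost.
\item[(c)] \emph{Applications}. We obtain the optimal distribution-free rate for half-spaces, which index the distribution functions of all one-dimensional projections. We also treat Vapnik--Chervonenkis (VC) classes and semialgebraic sets.
\end{itemize}

Section~\ref{sec:prelim} fixes notation and describes earlier work. Section~\ref{sec:method} presents the coupling method, and Section~\ref{sec:theory} states the main theorem. Section~\ref{sec:app} gives applications, and Section~\ref{sec:disc} records what remains open. All proofs are in the appendices.

\section{Preliminary}\label{sec:prelim}

\subsection{Setup}

Let $X_1,X_2,\ldots$ be independent and identically distributed (i.i.d.) with law $P$ on a measurable space $\mathcal X$.

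\begin{assumption}[Index Class]\label{a:class}
$\F$ is a countable class of measurable functions from $\mathcal X$ to $[-1,1]$.
\end{assumption}

Put $S_n(f)=\sum_{i\le n}\{f(X_i)-Pf\}$ and $\|y\|_\F=\sup_{f\in\F}|y(f)|$. A \emph{$P$-bridge} is a centred Gaussian process on $\F$ with covariance $\Sigma(f,f')=P(ff')-Pf\,Pf'$. We write $G_t$ for a centred Gaussian process with covariance $t\Sigma$. The \emph{discrepancy} of $\F$ and its \emph{distribution-free coupling error} are
\begin{align*}
\disc(n)&=\max_{m\le n}\ \sup_{x_1,\ldots,x_m\in\mathcal X}\ \min_{\sigma\in\{\pm1\}^m}\ \sup_{f\in\F}\Big|\sum_{i\le m}\sigma_if(x_i)\Big|,\\
b(n)&=\max_{m\le n}\ \sup_P\ \inf\ \E\|S_m-G_m\|_\F ,
\end{align*}
where the infimum is over couplings and $b(0)=0$. An error divided by $\sqrt n$ is called \emph{normalised}.

On $\R^n$ we use the inner product $\ip uv=n^{-1}\sum_iu_iv_i$ and its norm $\|\cdot\|$. Gradients and Hessians refer to this inner product. Traces, operator norms and Hilbert--Schmidt norms are the usual ones. The letter $\xi$ denotes a vector of independent standard normal variables. For an origin-symmetric convex body $T$, let $|\cdot|_T$ be the norm with unit ball $T$, and let $\|z\|_{T^\circ}=\max_{v\in T}\ip vz$. Let $N(T,s)$ be the least number of $\ell^\infty$-balls of radius $s$ that cover $T$. The symbol $\lesssim$ hides constants that depend only on the parameters $\kappa$ and $A$ introduced below.

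\subsection{Strong Approximation and Existing Approaches}\label{sec:review}

For the uniform law on $[0,1]^d$ and VC classes of sets with regular boundaries, Massart \cite{Massart} obtained the normalised rate $n^{-1/(2d)}(\log n)^{3/2}$. Rio \cite{Rio} improved it to $n^{-1/(2d)}(\log n)^{1/2}$ for regular densities and VC-type classes of bounded variation. Cattaneo and Yu \cite{CY} extended and sharpened this approach, notably for Lipschitz functions. Koltchinskii \cite{Kolt} worked on general spaces, under conditions on the Haar expansions of the functions. Beck's lower bound \cite{Beck} for Euclidean balls has order $n^{-1/(2d)}$.

For arbitrary distributions, Dudley and Philipp \cite{DP} approximated $S_n$ by the partial sums of one sequence of independent bridges. Berthet and Mason \cite{BM} treated classes with $L^2$ covering numbers $O(\epsilon^{-v})$. Their normalised rate for a fixed $n$ is $n^{-1/(2+5v)}$ up to logarithms, and their exponent for all $n$ simultaneously is smaller. For half-planes $v=4$, so this rate is $n^{-1/22}$.

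Discrepancy theory, by contrast, has sharp bounds. Spencer \cite{Spencer} showed that well-chosen signs avoid the logarithm incurred by random signs. Matou\v sek \cite{Mat95} proved that half-spaces in $\R^d$ have discrepancy $O(n^{1/2-1/(2d)})$. Such results produce one good sign vector. A coupling must reproduce two prescribed laws exactly, and this is the difficulty in transferring them.

\section{Methodology}\label{sec:method}

\subsection{A Coupling Inequality for General Norms}

A positive semidefinite matrix function $\tau$ is a \emph{Stein kernel} for an integrable random vector $Y\in\R^n$ if
\[
\E\ip Y{\nabla u(Y)}=n^{-1}\E\tr\{\tau(Y)\nabla^2u(Y)\}
\]
for all smooth $u$ with bounded first and second derivatives. For a positive definite $H$ with eigenvalues $\lambda_a$ and a symmetric $D$, define
\begin{equation}\label{eq:J}
\J(H,D)=\frac1n\sum_{a,b}\min(\lambda_a,\lambda_b)D_{ab}^2=\frac1n\int_0^\infty\|Q_tDQ_t\|_{\rm HS}^2\,dt .
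\end{equation}
Here the entries $D_{ab}$ are taken in an eigenbasis of $H$, and $Q_t$ is the spectral projection of $H$ onto $(t,\infty)$.

Call $\Phi:\R^n\to[0,\infty)$ a \emph{potential with upper Hessian $H$} if $\Phi$ is convex, $\nabla\Phi$ is bounded and Lipschitz, $H(z)$ is positive definite and continuous in $z$, and at every $z$
\begin{equation}\label{eq:upper}
\Phi(z+a)\le\Phi(z)+\ip{\nabla\Phi(z)}a+\tfrac12\ip a{H(z)a}+o(\|a\|^2).
\end{equation}

\begin{lemma}\label{lem:couple}
Let $\Phi$ be a potential with upper Hessian $H$. If $Y$ has a density and a bounded Stein kernel $\tau$, then $Y$ and $\xi$ can be coupled so that
\[
\E\Phi(Y-\xi)\le\Phi(0)+2\,\E\sup_z\J\{H(z),\tau(Y)-I\}.
\]
\end{lemma}

The Euclidean prototype of this bound is the inequality between the quadratic Wasserstein distance and the Stein discrepancy \cite{LNP}. Our proof applies the doubling-of-variables argument of viscosity theory \cite{CIL} to Kantorovich potentials. The minimum in \eqref{eq:J} is essential. It says that a large eigenvalue of $H$ is expensive only if $D$ links its eigenvector to eigenvectors that also have large eigenvalues.

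\subsection{A Potential Built from Denoising}\label{sec:potential}

Call an origin-symmetric convex body $T\subset\R^n$ \emph{$A$-admissible} if
\begin{equation}\label{eq:adm}
\log N(T,s)\le An\,s^{-5/4}\qquad\text{for all }s>0.
\end{equation}
Let $\mathcal D=\{1,\frac12,\frac14,\ldots\}\cap[1/n,1]$. For $x\in\mathcal D$, set $s_x=c_0x^{-13/10}$, where $c_0=c_0(A)$ is fixed in Appendix~\ref{app:potential}. Define
\begin{align}
M_x(y)&=\min_w\big\{|w|_T+\tfrac12x^{8/5}\|y-w\|^2\big\},\label{eq:M}\\
\psi(v)&=\tfrac12n^{-8/5}\|v\|^2+\sum_{x\in\mathcal D}x^{0.001}\,\E\{M_x(v+s_x\xi)-M_x(s_x\xi)\},\label{eq:psi}\\
\Phi(z)&=\max_{v\in T}\{\ip vz-\psi(v)\}+\max_T\psi .\label{eq:Phi}
\end{align}
The minimiser in \eqref{eq:M} is the atomic-norm denoiser of \cite{BTR}. Regularised maxima like \eqref{eq:Phi} have been used to control the $\ell^\infty$ norm in discrepancy algorithms \cite{PV}. The regulariser \eqref{eq:psi} is designed for a general norm.

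\begin{lemma}\label{lem:potential}
If $T$ is $A$-admissible, then $\Phi(z)\ge\|z\|_{T^\circ}$ and $\Phi(0)\lesssim1$. Moreover, $\Phi$ is a potential with an upper Hessian $H$ such that
\[
\E\sup_z\J\{H(z),D\}\lesssim1
\]
for every diagonal matrix $D$ with independent centred entries in $[-1,1]$.
\end{lemma}

The supremum over $z$ lies inside the expectation because, under an optimal coupling, $Y-\xi$ may depend on $\tau(Y)$ in any way. To control it, we show that a Gaussian vector in any leading eigenspace of any $H(z)$ is close to a suitable multiple of $T$. This step uses Pisier's argument for bounding the Gaussian projection \cite{Pisier}. The entropy bound \eqref{eq:adm} then handles all these eigenspaces together.

\section{Theory}\label{sec:theory}

\begin{assumption}[Regular Growth]\label{a:h}
The function $h:[1,\infty)\to[1,\infty)$ is such that, for some $\kappa>0$, $h(t)/t^{1/5+\kappa}$ is nondecreasing and $h(t)/t^{1/2-\kappa}$ is nonincreasing.
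\end{assumption}

This allows $h(t)\asymp t^\gamma\{\log(2t)\}^\beta$ for every $\gamma\in(1/5,1/2)$ and $\beta\in\R$. The next lemma is the only place where the discrepancy enters the construction. It rests on the link between discrepancy and the shattering dimension of the convex hull (compare \cite{Mendelson}), together with an entropy theorem of Rudelson and Vershynin \cite{RV}.

\begin{lemma}\label{lem:entropy}
Suppose that Assumptions~\ref{a:class} and \ref{a:h} hold and that $\disc\le h$. For $x_1,\ldots,x_n\in\mathcal X$, let $T$ be the closed convex hull of the vectors $\pm\{n/h(n)\}(f(x_i))_{i\le n}$, $f\in\F$. Then $T$ satisfies \eqref{eq:adm} with $A=A(\kappa)$.
\end{lemma}

\begin{theorem}\label{thm:main}
Let Assumption~\ref{a:class} hold.
\begin{enumerate}
\item[(a)] Suppose that $h$ satisfies Assumption~\ref{a:h} and that $\disc(n)\le h(n)$ for all $n$. For every $P$, one can construct i.i.d.\ $X_1,X_2,\ldots$ with law $P$ and i.i.d.\ $P$-bridges $Z_1,Z_2,\ldots$ on one probability space so that
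\[
\E\Big\|S_n-\sum_{i\le n}Z_i\Big\|_\F\le C_\kappa\,h(n)\qquad\text{for all }n\ge1 .
\]
The constant depends only on $\kappa$.
\item[(b)] There are absolute constants $C$ and $\delta\in(0,1)$ such that
\[
\disc(n)\le C+C\sum_{j\ge0}b\big(\lfloor(1-\delta)^jn\rfloor\big).
\]
\item[(c)] For every $h$ satisfying Assumption~\ref{a:h},
\[
b(n)=O(h(n))\quad\Longleftrightarrow\quad\disc(n)=O(h(n)).
\]
Also, $b(n)=o(h(n))$ implies $\disc(n)=o(h(n))$.
\end{enumerate}
\end{theorem}

Part (a) is the main assertion. Its hypothesis is deterministic, and its constant does not depend on $P$, on $\mathcal X$ or on the size of $\F$. Part (b) follows from partial colouring \cite{Rothvoss} and shows that the hypothesis is necessary.

\begin{remark}[Slow Growth]
Some lower bound on the growth of $h$ is needed. Half-lines have bounded discrepancy, whereas their optimal coupling error has order $\log n$ \cite{KMT}.
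\end{remark}

\section{Application}\label{sec:app}

We use three known discrepancy bounds for classes of sets, each with $d\ge2$; see \cite{MatBook}.
\begin{itemize}
\item If any $m$ points have $O(m^d)$ traces, then $\disc(n)=O(n^{1/2-1/(2d)})$ \cite{Mat95}. This covers VC dimension $d$ and half-spaces in $\R^d$.
\item If any $m$ sets generate $O(m^d)$ atoms, then $\disc(n)=O(n^{1/2-1/(2d)}\sqrt{\log n})$ \cite{MWW}. This covers semialgebraic sets of bounded complexity in $\R^d$.
\item Half-spaces in $\R^d$ have $\disc(n)\ge c_d\,n^{1/2-1/(2d)}$ \cite{Alexander,CMS}.
\end{itemize}
Since $1/2-1/(2d)\ge1/4$, Theorem~\ref{thm:main} gives the following.

\begin{corollary}
Let $d\ge2$. For every $P$, the normalised error $n^{-1/2}\E\|S_n-\sum_{i\le n}Z_i\|_\F$ can be made
\begin{enumerate}
\item[(a)] $O(n^{-1/(2d)})$ for half-spaces in $\R^d$ and for every countable class of sets of VC dimension $d$;
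\item[(b)] $O(n^{-1/(2d)}\sqrt{\log n})$ for every countable class of semialgebraic sets of bounded complexity in $\R^d$.
\end{enumerate}
The constants do not depend on $P$. For half-spaces, no rate $o(n^{-1/(2d)})$ holds uniformly in $P$, even if the coupling may change with $n$.
\end{corollary}

For half-spaces, apply the theorem to those with rational parameters. Every half-space is a pointwise limit of these, and a bridge indexed by a VC class has a version that is continuous in $L^2(P)$. The bound therefore extends to all half-spaces. Thus the empirical distribution functions of all projections $\theta^\top X_i$ are approximated jointly, with no density or moment assumption.

\section{Discussion}\label{sec:disc}

Within the range of Assumption~\ref{a:h}, distribution-free strong approximation and discrepancy minimisation have the same rates. A bound for either problem, including its logarithmic factors, passes to the other.

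We do not settle growth exponents in $(0,1/5]$, or polylogarithmic growth as for orthants. The threshold $1/5$ comes from the exponent count in Step~5 of Appendix~\ref{app:potential}, and we do not know whether it is needed. Our error bound is in mean for each $n$. We do not prove an almost sure bound of the same order. Finally, the optimality is in the worst case over $P$, and a particular law may admit a faster rate.

\appendix

\section{Proofs of Lemmas \ref{lem:couple} and \ref{lem:entropy}}

\begin{proof}[Proof of Lemma~\ref{lem:couple}]
By Kantorovich duality \cite[Theorem 5.10]{Villani}, there are a coupling and functions
\[
u(y)=\inf_{y'}\{\Phi(y-y')+w(y')\},\qquad w(y')=\sup_y\{u(y)-\Phi(y-y')\}
\]
with $u(Y)-w(\xi)=\Phi(Z)$ almost surely, where $Z=Y-\xi$. Both functions are Lipschitz, $u$ is semiconcave, and $w$ is semiconvex. Both marginals have densities. By Alexandrov's theorem, $u$ and $w$ almost surely have second-order expansions at $Y$ and $\xi$. Denote their Hessians there by $U$ and $V$.

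The function $u(y)-w(y')-\Phi(y-y')$ is maximal at $(Y,\xi)$. With \eqref{eq:upper}, this gives $\nabla u(Y)=\nabla w(\xi)=\nabla\Phi(Z)$ and
\begin{equation}\label{eq:contact}
\ip a{Ua}-\ip{a'}{Va'}\le\ip{a-a'}{H(Z)(a-a')}\qquad\text{for all }a,a'.
\end{equation}
Apply the Stein identities for $Y$ and $\xi$ to mollifications of $u$ and $w$. Their gradients are uniformly bounded. Their Hessians are uniformly bounded above and below, respectively. Gradients and Hessians converge wherever a second-order expansion exists. Convexity and Fatou's lemma therefore give
\begin{equation}\label{eq:stein}
\E\Phi(Z)-\Phi(0)\le\E\ip Z{\nabla\Phi(Z)}\le n^{-1}\E\{\tr(\tau U)-\tr V\}.
\end{equation}

We bound the last integrand pointwise. Let $D=\tau(Y)-I$ and $H=(1+\epsilon)H(Z)$ with $\epsilon>0$. Taking $a'=0$ in \eqref{eq:contact} gives $U\prec H$. Maximising over $a$ then gives $V\succeq U+U(H-U)^{-1}U$. With $S=H^{-1/2}UH^{-1/2}\prec I$ and $M=H^{1/2}DH^{1/2}\succeq-H$, we obtain
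\[
\tr(\tau U)-\tr V\le\tr(MS)-\tr\{HS^2(I-S)^{-1}\}=\sum_i\Big(m_is_i-\frac{p_is_i^2}{1-s_i}\Big).
\]
Here $s_i<1$ are the eigenvalues of $S$, and $m_i\ge-p_i$ and $p_i>0$ are the diagonal entries of $M$ and $H$ in an eigenbasis of $S$. The $i$th term equals
\[
m_i+2p_i-(m_i+p_i)(1-s_i)-\frac{p_i}{1-s_i}\le\big(\sqrt{m_i+p_i}-\sqrt{p_i}\big)^2\le\frac{m_i^2}{p_i}.
\]
Let $L$ be diagonal in that basis with entries $m_i/p_i$. Pass to an eigenbasis of $H$, with eigenvalues $\lambda_a$, and complete the square:
\[
\sum_i\frac{m_i^2}{p_i}=2\tr(ML)-\tr(HL^2)\le\sum_{a,b}\frac{2\lambda_a\lambda_b}{\lambda_a+\lambda_b}D_{ab}^2\le2n\,\J(H,D).
\]
Let $\epsilon\to0$ and substitute in \eqref{eq:stein}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
A set $I$ of coordinates is \emph{$s$-shattered} by $T$ if there are levels $\ell_i$ such that, for every $I'\subset I$, some $v\in T$ has $v_i\ge\ell_i+s$ on $I'$ and $v_i\le\ell_i$ on $I\setminus I'$. Let $\mathrm{fat}(T,s)$ be the largest size of such a set.

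Suppose that $I$ is $s$-shattered and $|I|=m\ge1$. For any signs $\sigma_i$ there are $v,v'\in T$ with $\sigma_i(v_i-v_i')\ge s$ on $I$. Signs of least discrepancy give $sm\le2nh(m)/h(n)$, so $s\le2(n/m)^{4/5-\kappa}$. Hence
\[
\mathrm{fat}(T,s)\le n\min\{1,(2/s)^q\},\qquad q=(4/5-\kappa)^{-1}>5/4 .
\]

We use the following case of \cite[Theorem 4.4]{RV}. There are absolute constants $C$ and $c>0$ such that any subset of $[-1,1]^n$ that is $\frac14$-separated in $\ell^\infty$ has log-cardinality at most $Ck\log^2(e^2n/k)$. Here $k$ is its shattering dimension at scale $c$, and the bound is $0$ if $k=0$.

Let $N'(s)$ be the $\ell^\infty$ packing number of $T$. Cover $T$ by $N'(4s)$ balls of radius $4s$, and apply the quoted bound in each ball after rescaling. The bound increases with $k\in[0,n]$, and $q>5/4$, so
\[
\log N'(s)\le\log N'(4s)+C_\kappa\,n s^{-5/4}.
\]
Iterate until $N'=1$, and use $N(T,s)\le N'(s)$.
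\end{proof}

\section{Proof of Lemma \ref{lem:potential}}\label{app:potential}

We use Dudley's entropy bound in the following form. Let $\mathcal U\subset\R^n$ contain $0$ and have $\|\cdot\|$-radius at most $R$. Suppose that its $\|\cdot\|$-entropy at each scale $\epsilon$ is $\lesssim n(L/\epsilon)^{5/4}$. If $\eta$ is standard Gaussian, or has independent centred coordinates in $[-1,1]$, then
\begin{equation}\label{eq:dudley}
\Big(\E\sup_{u\in\mathcal U}\ip u\eta^2\Big)^{1/2}\lesssim\int_0^R(L/\epsilon)^{5/8}\,d\epsilon\lesssim R^{3/8}L^{5/8}.
\end{equation}

\paragraph{Step 1: the potential and its upper Hessian.}
The function $M_x$ is convex, even and $1$-Lipschitz for $|\cdot|_T$. Each expectation in \eqref{eq:psi} therefore lies in $[0,1]$ for $v\in T$. By \eqref{eq:adm}, $N(T,s)=1$ for some $s\lesssim n^{4/5}$, so $\|v\|\lesssim n^{4/5}$ on $T$. Thus $0\le\psi\lesssim1$ on $T$. This gives $\Phi\ge\|\cdot\|_{T^\circ}$ and $\Phi(0)\lesssim1$.

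Let $w_x(y)$ be the minimiser in \eqref{eq:M}. It is a proximal map, so it is $1$-Lipschitz with a symmetric Jacobian between $0$ and $I$ almost everywhere. Moreover $\nabla M_x(y)=x^{8/5}\{y-w_x(y)\}$. Let $\Pi_x=\Pi_x(v)$ be the expected Jacobian of $w_x$ at $v+s_x\xi$. Then $0\preceq\Pi_x\preceq I$, the function $\psi$ is smooth, and
\begin{equation}\label{eq:hess}
\nabla^2\psi(v)=n^{-8/5}I+\sum_{x\in\mathcal D}x^{1.601}(I-\Pi_x).
\end{equation}
By strong convexity, the maximiser $v(z)$ in \eqref{eq:Phi} is Lipschitz in $z$ and equals $\nabla\Phi(z)$. Put $v=v(z)$ and $v'=v(z+a)$. First-order optimality gives $\ip{v'-v}{z-\nabla\psi(v)}\le0$, and hence
\[
\Phi(z+a)-\Phi(z)-\ip va\le\ip{v'-v}a-\{\psi(v')-\psi(v)-\ip{\nabla\psi(v)}{v'-v}\}.
\]
Taylor expansion and completion of the square prove \eqref{eq:upper} with $H(z)=\{\nabla^2\psi(v(z))\}^{-1}$.

\paragraph{Step 2: the linear part of the denoiser.}
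Fix $v\in T$ and $x\in\mathcal D$. Let $W=\sup\{\ip u\xi:u\in T,\ \|u\|\le x^{-4/5}\}$. By \eqref{eq:dudley}, $W\le C_1x^{-3/10}$ with probability at least $1/2$, for some $C_1=C_1(A)$. Set $c_0=1/(2C_1)$.

The support function of an intersection is the infimal convolution of the support functions. So we can write $\xi=\xi_1+\xi_2$ with $\|\xi_1\|_{T^\circ}+x^{-4/5}\|\xi_2\|=W$. Let $\varrho$ be the $\|\cdot\|$-distance from $\xi$ to the set $\{\|\cdot\|_{T^\circ}\le C_1x^{-3/10}\}$. Its median is at most $C_1\sqrt x$. Gaussian concentration and $x\ge1/n$ give $\E\varrho^4\lesssim x^2$.

Let $w=w_x(v+s_x\xi)$ and $F=w-v$. Comparing the values of \eqref{eq:M} at $w$ and at $v$ gives
\[
|w|_T+\tfrac12x^{8/5}\|F\|^2\le1+c_0x^{3/10}\ip\xi F\le1+\tfrac12|F|_T+c_0x^{3/10}\varrho\|F\|.
\]
Since $|F|_T\le|w|_T+1$, it follows that $|F|_T+x^{8/5}\|F\|^2\lesssim1+\varrho^2/x$. Therefore
\begin{equation}\label{eq:F}
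\E|F|_T^2\lesssim1,\qquad\E\|F\|^2\lesssim x^{-8/5}.
\end{equation}
Let $F=\sum_lF_l$ be the Hermite expansion of $F$ as a function of $\xi$. Gaussian integration by parts gives $F_1=s_x\Pi_x\xi$. Thus
\begin{equation}\label{eq:HS}
\|\Pi_x\|_{\rm HS}^2=n\,\E\|\Pi_x\xi\|^2\lesssim nx .
\end{equation}

Fix an integer $m\ge1$. Bernstein's inequality gives $|q'(0)|\le2m\max_{|t|\le1/2}|q(t)|$ for polynomials of degree at most $m$. By the Hahn--Banach theorem, there is a signed measure $\omega$ on $[-\frac12,\frac12]$ of total variation at most $2m$ with $\int t^l\,d\omega=\mathbf 1(l=1)$ for $0\le l\le m$. Define
\[
\widetilde F(\xi)=\int\E\big\{F(t\xi+\sqrt{1-t^2}\,\xi')\,\big|\,\xi\big\}\,d\omega(t)=F_1+\sum_{l>m}F_l\int t^l\,d\omega ,
\]
where $\xi'$ is an independent copy of $\xi$. Apply Jensen's inequality to the first expression and orthogonality to the second. By \eqref{eq:F},
\begin{equation}\label{eq:pisier}
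\big(\E|\widetilde F/s_x|_T^2\big)^{1/2}\lesssim m\,x^{13/10},\qquad\big(\E\|\Pi_x\xi-\widetilde F/s_x\|^2\big)^{1/2}\lesssim m\,2^{-m}.
\end{equation}

\paragraph{Step 3: Gaussian vectors in leading eigenspaces.}
Fix $\mu\in\mathcal D$ and put $t_\mu=\mu^{-1.601}$. From now on, $\lessapprox$ means $\lesssim$ up to a fixed power of $\log(e/\mu)$. Call a random vector $g$ \emph{$r$-inscribed} if there is a random vector $\tilde g$ with
\[
\E|\tilde g|_T^2\lessapprox r^2,\qquad\E\|g-\tilde g\|^2\lesssim\mu^{10}.
\]
Take $m\asymp\log(e/\mu)$ in \eqref{eq:pisier}. Then $\Pi_x\xi$ is $r_x$-inscribed, where $r_x=x^{13/10}$. Conditioning on $Q\xi$ shows that $\Pi_xQ\xi$ is also $r_x$-inscribed, for every orthogonal projection $Q$.

Fix $z$ and $t\ge2t_\mu$. Let $Q_t$ be the spectral projection of $H(z)$ onto $(t,\infty)$, and take $v=v(z)$. For $u$ in the range of $Q_t$ and $x\in\mathcal D\cap[\mu,1]$, equation \eqref{eq:hess} gives
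\begin{equation}\label{eq:leak}
\|(I-\Pi_x)u\|^2\le\ip u{(I-\Pi_x)u}\le\tfrac12(\mu/x)^{8/5}\|u\|^2 .
\end{equation}
The case $x=\mu$ and \eqref{eq:HS} show that $Q_t$ has rank $\lesssim n\mu$.

Let $Q$ be the orthogonal projection onto any subspace of this range of dimension $j>n\mu^2$. Let $\nu$ be the power of two with $\nu/2<j/n\le\nu$, so that $\mu^2\le\nu\lesssim\mu$ and $\nu\le1$. Decompose $g=Q\xi$ as
\begin{equation}\label{eq:decomp}
g=\sum_{x\in\mathcal D\cap[\mu,1]}g_x+(I-\Pi_1)g,\qquad g_\mu=\Pi_\mu g,\quad g_x=(\Pi_x-\Pi_{x/2})g\ \ (x>\mu).
\end{equation}
Each $g_x$ is $r_x$-inscribed, and it is the image of $\xi$ under a matrix of operator norm at most one. By \eqref{eq:leak},
\[
\E\|g_x\|^2\lesssim\alpha_x^2,\quad\text{where }\alpha_x=\sqrt\nu\,(\mu/x)^{4/5},\qquad\E\|(I-\Pi_1)g\|^2\le\nu\mu^{8/5}.
\]

\paragraph{Step 4: large coordinates.}
We claim that, for $0<\lambda\le1$,
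\begin{equation}\label{eq:tail}
\E\big\|(|g_x|-\lambda)_+\big\|^2\lessapprox(r_x/\lambda)^{5/4},
\end{equation}
where the operations act on each coordinate. Let $K_i\le1$ be the variance of the $i$th coordinate of $g_x$. Put $\mathcal I=\{i:K_i>\lambda^2\}$ and $S=n^{-1}\sum_{i\in\mathcal I}K_i$, so that $|\mathcal I|/n\le S/\lambda^2$. We first show that $S\lessapprox(r_x/\lambda)^{5/4}$. Since $\mu^5\le r_x^{5/4}$, we may assume $S\ge\mu^5$.

The covariance of $g_x$ is at most $I$. Adding an independent centred Gaussian vector to $g_x$ therefore produces a standard Gaussian $\xi'$, and $S=\E\ip{\mathbf 1_{\mathcal I}g_x}{\xi'}$. The set
\[
\mathcal U=\{\mathbf 1_{\mathcal I}u:\ |u|_T\le r_x,\ \|\mathbf 1_{\mathcal I}u\|\le\sqrt S\}
\]
satisfies the hypothesis of \eqref{eq:dudley} with $R=\sqrt S$ and $L=r_x\sqrt S/\lambda$. Also $\mathbf 1_{\mathcal I}\tilde g_x\in\zeta\,\mathcal U$ for a random scalar $\zeta$ with $\E\zeta^2\lessapprox1$. By the Cauchy--Schwarz inequality,
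\[
S\lessapprox\sqrt S\,(r_x/\lambda)^{5/8}+\mu^5 ,
\]
which gives the bound on $S$.

The $i$th coordinate contributes at most $3n^{-1}K_i\min(1,K_i/\lambda^2)$ to \eqref{eq:tail}. Group the coordinates by the dyadic size $\lambda'$ of $\sqrt{K_i}$, and apply the bound on $S$ at each $\lambda'$. The total is
\[
\lessapprox\sum_{\lambda'}(r_x/\lambda')^{5/4}\min\{1,(\lambda'/\lambda)^2\}\lesssim(r_x/\lambda)^{5/4},
\]
which proves \eqref{eq:tail}.

Now define
\[
\mathcal V_x=\big\{u:\ |u|_T\le r_x,\ \|u\|\le\alpha_x,\ \|(|u|-\lambda)_+\|\le(r_x/\lambda)^{5/8}\text{ for all dyadic }\lambda\le1\big\}.
\]
The constraints with $\lambda<r_x$ follow from $\|u\|\le\alpha_x\le1$, so only $O(\log(e/\mu))$ constraints matter. For $\zeta\ge1$ we have $(|u|/\zeta-\lambda)_+\le(|u|-\lambda)_+/\zeta$. Also $\mu^5\le\min(\alpha_x,r_x^{5/8})$. Hence $\tilde g_x\in\zeta_x\mathcal V_x$ for a random scalar with $\E\zeta_x^2\lessapprox1$. Put
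\[
B(x,x')=\sup\{|\ip u{Du'}|:\ u\in\mathcal V_x,\ u'\in\mathcal V_{x'}\}.
\]
Hold $D$ fixed and expand $n^{-1}\tr(DQ)=\E\ip g{Dg}$ by \eqref{eq:decomp}. The last term of \eqref{eq:decomp} and the errors $g_x-\tilde g_x$ together contribute $\lessapprox\nu\mu^{4/5}+\mu^5\lesssim\sqrt\nu\,\mu$. Therefore
\begin{equation}\label{eq:trace}
n^{-1}|\tr(DQ)|\lessapprox\Gamma_\nu:=\sqrt\nu\,\mu+\sum_{\mu\le x\le x'\le1}B(x,x').
\end{equation}
The variable $\Gamma_\nu$ depends on $D$, $\mu$ and $\nu$, but not on $z$, $t$ or $Q$.

\paragraph{Step 5: the bilinear suprema.}
Expectations are now over $D$. Fix $x\le x'$, and write $r,\alpha$ and $r',\alpha'$ for the parameters at $x$ and $x'$. For dyadic $\lambda\le1/2$, let $u^\lambda=\operatorname{sgn}(u)\min\{(|u|-\lambda)_+,\lambda\}$. Then
\[
u=\sum_\lambda u^\lambda+\operatorname{sgn}(u)(|u|-1)_+ .
\]
The last term contributes at most $r^{5/8}\alpha'$ to $B(x,x')$. On $\mathcal V_x$ we have $\|u^\lambda\|\le\beta_\lambda:=\min\{\alpha,(r/\lambda)^{5/8}\}$. The coordinatewise products $u^\lambda u'$ have norm at most $\lambda\alpha'$, and
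\[
\|u^\lambda u'-\bar u^\lambda\bar u'\|\le\alpha'\|u-\bar u\|_\infty+\beta_\lambda\|u'-\bar u'\|_\infty .
\]
So \eqref{eq:dudley} applies to these products with $R=\lambda\alpha'$ and $L=r\alpha'+r'\beta_\lambda$.

The quantity $\lambda^{3/8}\beta_\lambda^{5/8}$ grows like $\lambda^{3/8}$ up to $\lambda=r\alpha^{-8/5}$, and decays like $\lambda^{-1/64}$ afterwards. Summing over $\lambda$ gives $\{\E B(x,x')^2\}^{1/2}\lesssim B_1+B_2$, where
\[
B_1=r^{5/8}\alpha',\qquad B_2=r^{3/8}\alpha^{1/40}\,r'^{\,5/8}\alpha'^{\,3/8}.
\]
Trivially, also $B(x,x')\le B_0:=\alpha\alpha'$. With $y=x/\mu$ and $y'=x'/\mu$, so that $1\le y\le y'$,
\[
B_0=\nu(yy')^{-4/5},\qquad B_1\le\sqrt\nu\,\mu^{13/16}y^{1/80},\qquad B_2\le\mu^{13/10}\nu^{1/5}(yy')^{41/80}.
\]
If $y\le\mu^{-1/5}$, then $B_1\le\sqrt\nu\,\mu^{0.81}$. Otherwise $B_0\lesssim\sqrt\nu\,\mu^{0.82}$. Next, since $\nu\lesssim\mu$,
\[
\min(B_0,B_2)\le B_0^{41/105}B_2^{64/105}\le\mu^{416/525}\nu^{269/525}\lesssim\sqrt\nu\,\mu^{169/210}.
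\]
As $169/210>0.804$, we conclude that
\begin{equation}\label{eq:Gamma}
\E\Gamma_\nu^2\lessapprox\nu\,\mu^{1.608}.
\end{equation}

\paragraph{Step 6: summation.}
Let $\theta_1\ge\theta_2\ge\cdots$ be the positive eigenvalues of $Q_tDQ_t$. They are at most $1$. For $j>n\mu^2$, apply \eqref{eq:trace} to the span of the first $j$ eigenvectors. This gives $\theta_j\lessapprox\Gamma_\nu/\nu$. The negative eigenvalues are treated in the same way. There are $O(\log(e/\mu))$ relevant values of $\nu$, and each accounts for at most $n\nu$ indices. By \eqref{eq:Gamma},
\[
\E\sup_z\sup_{t\ge2t_\mu}n^{-1}\|Q_tDQ_t\|_{\rm HS}^2\lessapprox\mu^2+\sum_\nu\E\Gamma_\nu^2/\nu\lessapprox\mu^{1.608}.
\]
By \eqref{eq:hess}, $Q_t=0$ for $t\ge n^{8/5}$. The intervals $[2t_\mu,8t_\mu]$, $\mu\in\mathcal D$, cover $[2,n^{8/5}]$. Hence \eqref{eq:J} gives, for a fixed $C$,
\[
\E\sup_z\J\{H(z),D\}\lesssim1+\sum_{\mu\in\mathcal D}\mu^{1.608-1.601}\log^C(e/\mu)\lesssim1 .\tag*{$\square$}
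\]

\section{Proof of Theorem \ref{thm:main}}

\subsection{Part (a)}

Assume first that $\F$ is finite. Let $\mathcal W$ be the $1$-Wasserstein distance for $\|\cdot\|_\F$. Take i.i.d.\ pairs $(X_i,X_i')$ with law $P\otimes P$, and put $d_i(f)=\{f(X_i)-f(X_i')\}/2$. These vectors are centred, with covariance $\Sigma/2$. Let $\sigma_i$ be independent uniform signs. Write $\mathcal L_d$ for the conditional law given the pairs, and define
\[
\gamma_k=\E\,\mathcal W\Big\{\mathcal L_d\Big(\sum_{i\le k}\xi_id_i\Big),G_{k/2}\Big\},\qquad\rho_k=\E\,\mathcal W\Big\{\mathcal L_d\Big(\sum_{i\le k}\sigma_id_i\Big),G_{k/2}\Big\}.
\]

Given $k$ pairs, apply Lemma~\ref{lem:entropy} to their $2k$ points. Map the resulting set to $\R^k$ by taking a quarter of the difference within each pair. Then add the cube $[-1,1]^k$. The map contracts $\ell^\infty$ distances and the cube satisfies \eqref{eq:adm}. We therefore obtain a body $T$ that is $A$-admissible, with $A$ depending only on $\kappa$, and
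\begin{equation}\label{eq:normbound}
\Big\|\sum_{i\le k}z_id_i\Big\|_\F\le h(2k)\,\|z\|_{T^\circ}\qquad(z\in\R^k).
\end{equation}

\paragraph{Step 1: $\gamma_k\lesssim h(k)$.}
Given $2k$ pairs, let $D$ be diagonal with entries $\sigma_1,-\sigma_1,\ldots,\sigma_k,-\sigma_k$. It is the sum of two diagonal matrices $D_1$ and $D_2$, each with independent centred entries, and $\J(H,D)\le2\J(H,D_1)+2\J(H,D_2)$.

Conditionally on the signs, the vector $(I+\theta D)^{1/2}\xi$ has a density and the Stein kernel $I+\theta D$, for $0<\theta<1$. Apply Lemmas~\ref{lem:couple} and \ref{lem:potential} with \eqref{eq:normbound}, and let $\theta\to1$. Given the pairs and signs, the laws of $\sum_{i\le2k}(1+D_{ii})^{1/2}\xi_id_i$ and $\sum_{i\le2k}\xi_id_i$ are then at expected distance $\lesssim h(k)$.

The first sum is $\sqrt2$ times a sum over $k$ selected pairs, and these pairs are i.i.d. Thus $\sqrt2\,\gamma_k\le\gamma_{2k}+Ch(k)$. Since $\F$ is finite, the law of large numbers for the covariance matrix gives $\gamma_k/\sqrt k\to0$. Iteration and Assumption~\ref{a:h} yield
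\[
\gamma_k\lesssim\sum_{j\ge0}2^{-j/2}h(2^jk)\lesssim h(k).
\]

\paragraph{Step 2: $\rho_k\lesssim h(k)$.}
Let $p$ and $q$ be the densities of $\xi_1+\sigma_1$ and $\xi_1+U$, where $U$ is independent and uniform on $[-1,1]$. For smooth $u$ with bounded derivative,
\[
\E(\xi_1+\sigma_1)u(\xi_1+\sigma_1)=\E u'(\xi_1+\sigma_1)+\E u'(\xi_1+U).
\]
So $1+q/p$ is a Stein kernel for $\xi_1+\sigma_1$. With $\varphi$ the normal density, $p(t)=e^{-1/2}\varphi(t)\cosh t$ and $q(t)\le\varphi(t)\cosh t$. Hence $Y=(\xi+\sigma)/\sqrt2$ has a diagonal Stein kernel whose entries are independent, have mean one, and lie in $[\frac12,\frac32]$. Lemmas~\ref{lem:couple} and \ref{lem:potential} with \eqref{eq:normbound} give
\begin{equation}\label{eq:smooth}
\mathcal W\Big\{\mathcal L_d\Big(\sum_{i\le k}(\xi_i+\sigma_i)d_i\Big),\ \mathcal L_d\Big(\sqrt2\sum_{i\le k}\xi_id_i\Big)\Big\}\lesssim h(k).
\end{equation}

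For $k\ge2$, let $k'=\lceil k/2\rceil$ and $k''=\lfloor k/2\rfloor$. Start from $\sum_{i\le k}\sigma_id_i$ and make four replacements, conditionally on the pairs. Each uses the fact that adding a common independent summand does not increase $\mathcal W$.
\begin{enumerate}
\item Replace the first $k'$ terms by an independent $G_{k'/2}$. The expected cost is $\rho_{k'}$.
\item Split an independent $G_{k''/2}$ off this Gaussian, and replace it by $\sum_{i>k'}\xi_id_i$. The expected cost is $\gamma_{k''}$.
\item Apply \eqref{eq:smooth} to the last $k''$ pairs. The cost is $\lesssim h(k)$.
\item Replace $\sqrt2\sum_{i>k'}\xi_id_i$ by $G_{k''}$. The expected cost is $\sqrt2\,\gamma_{k''}$.
\end{enumerate}
The result is Gaussian with covariance $\{(k'-k'')/2+k''\}\Sigma=k\Sigma/2$. Hence $\rho_k\le\rho_{k'}+Ch(k)$. Since $\rho_1\le\gamma_1+2$, Assumption~\ref{a:h} gives $\rho_k\lesssim h(k)$.

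\paragraph{Step 3: one coupling for all sample sizes.}
We use a dyadic scheme in the time index, in the manner of \cite{KMT}. Let $N$ be a power of two, and attach a list of $N$ i.i.d.\ points to the block $\{1,\ldots,N\}$. Process the dyadic blocks from longest to shortest.

Group the list of a block $B$ of length $2k$ into $k$ consecutive pairs. Given everything generated so far, draw uniform signs $\sigma$ and a copy $G^B$ of $G_{k/2}$, coupled optimally for the cost $\|\sum_i\sigma_id_i-G^B\|_\F$. The coupling can be chosen measurably \cite[Corollary 5.22]{Villani}. Send the first member of pair $i$ to the left half of $B$ if $\sigma_i=1$, and to the right half otherwise. Send the other member to the other half.

The conditional law of the signs, given the past, is always uniform. So every list is i.i.d., and the blocks of length one carry an i.i.d.\ sample $X_1,\ldots,X_N$. Likewise, the conditional law of $G^B$ does not depend on the past, so the $G^B$ are independent.

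The sum of $f(X_i)$ over the left half of $B$, minus the sum over the right half, equals $2\sum_i\sigma_id_i(f)$. Define $Z_1,\ldots,Z_N$ by requiring their corresponding differences to be $2G^B$ and their total to be an independent $G_N$. By orthogonality of the Haar basis, the $Z_i$ are i.i.d.\ bridges.

Expand the indicator of $\{1,\ldots,n\}$ in the constant function and the $\pm1$-valued Haar functions. The constant has coefficient $n/N$. For each length $2k$, at most one block has a nonzero coefficient, and its size is at most $\min(1,n/k)$. Therefore, for $n\le N$,
\[
\E\Big\|S_n-\sum_{i\le n}Z_i\Big\|_\F\le2\sum_{k\text{ dyadic}}\min(1,n/k)\,\rho_k+\frac{2|\F|\,n}{\sqrt N}\le C_\kappa h(n)+\frac{2|\F|\,n}{\sqrt N}.
\]

For a general $\F$, apply this to its first $m$ functions with $N=4^m$. Along a subsequence, the arrays $(f(X_i)-Pf,\,Z_i(f))_{i,f}$ converge in finite-dimensional distributions. Each of the two limiting arrays has the required law. The bound $C_\kappa h(n)$ persists by Fatou's lemma and monotone convergence. Finally, start from an i.i.d.\ sample and draw $(Z_i)$ from its conditional law given the array $(f(X_i)-Pf)_{i,f}$. This proves (a).

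\subsection{Parts (b) and (c)}

We use the subspace form of Rothvoss's partial colouring theorem \cite{Rothvoss}. There is an absolute $\delta\in(0,1)$ such that the following holds for all large $m$. Let $K$ be a closed symmetric convex subset of a linear hyperplane in $\R^m$, with standard Gaussian measure at least $e^{-\delta m}$ in that hyperplane. Then, for every $y\in(-1,1)^m$, some point of $(y+K)\cap[-1,1]^m$ has at least $\delta m$ coordinates equal to $\pm1$.

Equal points can be given opposite signs in pairs, so consider distinct points $x_1,\ldots,x_m$. Let $P$ be uniform on them, and let $k=\lceil\theta m\rceil$. Choose the absolute constant $\theta\in(0,1)$ so small that $2\binom{m+k}k\le e^{\delta m}$ for all large $m$.

The process $S_k$ takes at most $\binom{m+k}k$ values. Each has the form $f\mapsto\sum_iz_if(x_i)$ with $\sum_iz_i=0$. The process $G_k$ has the same form, with $z$ equal to $\sqrt{k/m}$ times a standard Gaussian vector in that hyperplane. Under an optimal coupling, $\|S_k-G_k\|_\F\le2b(m)$ with probability at least $1/2$. So $G_k$ lies within $2b(m)$ of one fixed value with probability at least $e^{-\delta m}$. By Anderson's inequality, the set
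\[
K=\Big\{z:\ \sum_iz_i=0,\ \ \sup_{f\in\F}\Big|\sum_iz_if(x_i)\Big|\le2\theta^{-1/2}b(m)\Big\}
\]
has Gaussian measure at least $e^{-\delta m}$ in the hyperplane.

Start from the zero vector on at most $n$ points, and apply the partial colouring theorem repeatedly to the coordinates not yet equal to $\pm1$. After $j$ rounds, at most $(1-\delta)^jn$ such coordinates remain. When their number is below an absolute constant, round them arbitrarily, at bounded cost. Adding the costs of the rounds proves (b).

Assumption~\ref{a:h} gives $h((1-\delta)^jn)\le(1-\delta)^{j/5}h(n)$ whenever $(1-\delta)^jn\ge1$. So (b) turns $b=O(h)$ into $\disc=O(h)$, and by dominated convergence it turns $b=o(h)$ into $\disc=o(h)$. The remaining implication in (c) is part (a), applied to a constant multiple of $h$. \hfill$\square$

\end{document}
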